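\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Soliton resolution for BO without decay]{Soliton resolution for the Benjamin--Ono equation without decay assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every solution of the Benjamin--Ono equation with real data in $H^s(\R)$, $s>-1/2$, decomposes into solitons and radiation as $t\to\pm\infty$. No spatial decay is assumed. The radiation is a free wave multiplied by $\exp(i\int_0^xu_0)$, and in general this factor cannot be removed. In particular, every solution tends to zero in $H^s$ on any region of size $o(t)$ around the origin. We also prove that the Lax operator has no singular continuous spectrum.
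\end{abstract}
\maketitle

\section{Introduction and main results}

We study real solutions of the initial value problem for the Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\begin{cases}
\partial_tu-\mathcal H\partial_x^2u+\partial_x(u^2)=0,\qquad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x).
\end{cases}
\end{equation}
Here $\mathcal H$ is the Hilbert transform, so that $\mathcal H\partial_x=|D|$ with $D=-i\partial_x$. The substitution $u(t,x)\mapsto-u(t,-x)$ leads to the sign convention of \cite{MP}.

The equation goes back to Benjamin \cite{Be} and Ono \cite{On}, as a model for internal waves in deep water. It is completely integrable, and its solitons are
\[
R_p(x-ct),\qquad R_p(x)=\frac{2\Im p}{|x+p|^2},\qquad c=\frac1{\Im p},\qquad \Im p>0 .
\]
Global well-posedness was obtained in $H^1(\R)$ by Tao \cite{Ta}, in $L^2(\R)$ by Ionescu and Kenig \cite{IK}, and in $H^s(\R)$ for all $s>-1/2$ by Killip, Laurens and Vi\c san \cite{KLV}. The problem is ill-posed for $s<-1/2$. By a solution we mean the one given by the continuous flow of \cite{KLV}.

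Our subject is the behavior of these solutions for large times. Mu\~noz and Ponce \cite{MP} considered $H^1$ solutions whose $L^1$ norm is $O(t^a)$, $0\le a<1/2$. By virial estimates they proved that
\begin{equation}\label{MP}
\liminf_{t\to\infty}\int\frac{u^2+(|D|^{1/2}u)^2}{1+(x/\ell(t))^2}\,dx=0,\qquad \ell(t)=\frac{c\,t^{1-a}}{\log t},
\end{equation}
and they left open whether the full limit exists. Decay along sequences of times without the $L^1$ condition, in smaller regions, was obtained in \cite{FLMP}. More recent progress rests on G\'erard's explicit formula \cite{Ge}:

\smallskip
{\it(i)} Gassot, G\'erard and Miller \cite{GGM} proved resolution into finitely many solitons and a free wave when $u_0,xu_0\in H^1$ and $x^2u_0$ is a constant plus an $L^2$ function.

\smallskip
{\it(ii)} Gassot and G\'erard \cite{GG} treated a class of infinite multisolitons, which carry no radiation. Pan and Tian \cite{PT1,PT2} obtained resolution with free radiation under weaker decay conditions, reaching data in $H^s\cap L^1$, $s>-1/2$, with infinitely many solitons.

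\smallskip
{\it(iii)} For arbitrary $u_0\in L^2$, Badreddine, Killip and Vi\c san \cite{BKV2} proved convergence to a soliton or to zero on each window of fixed width moving with constant speed. They note that it is unknown whether the Lax operator can have singular continuous spectrum, and what its effect on the dynamics would be.

\smallskip
We shall describe the solution on the whole line for every $u_0\in H^s$, $s>-1/2$. To state the result, write $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$, $\la f,g\ra=\int f\bar g$, $\Pi=\one_{[0,\infty)}(D)$, $\Pi_-=1-\Pi$ and $H^\alpha_+=\Pi H^\alpha$. For real $q\in H^s$, the Lax operator
\[
L_qf=Df-\Pi(qf)
\]
is self-adjoint and bounded below on $L^2_+$, with form domain $H^{1/2}_+$ and essential spectrum $[0,\infty)$; see \cite{KLV}. By Wu's identities \cite{Wu}, extended to this class in \cite{BKV1}, all its eigenvalues are negative and simple. Moreover, if $L_q\varphi=\lambda\varphi$ and $\|\varphi\|_2=1$, then $\widehat\varphi$ is continuous on $[0,\infty)$ and
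\begin{equation}\label{Wu}
\lambda\,\widehat\varphi(0)=-\la\varphi,\Pi q\ra,\qquad |\lambda|\,|\widehat\varphi(0)|^2=2\pi .
\end{equation}
Let $X^*$ be the closed operator on $L^2_+$ given by $\widehat{X^*f}=i\widehat f\,'$ on $(0,\infty)$, for $\widehat f\in H^1(0,\infty)$. Then $e^{-i\eta X^*}=\Pi e^{-i\eta x}$ for $\eta\ge0$. Finally, set $U_0(x)=\int_0^xu_0$. This is a continuous function, in general unbounded.

Our main result is the following.

\begin{thm}\label{T1}
Let $s>-1/2$, let $u_0\in H^s(\R)$ be real, and let $u$ solve \eqref{BO}. Let $\lambda_1<\lambda_2<\cdots$ be the eigenvalues of $L_{u_0}$ (none, finitely many or infinitely many), with normalized eigenfunctions $\varphi_j$. Then $\varphi_j$ is in the domain of $X^*$, and
\[
c_j=2|\lambda_j|,\qquad p_j=-\la X^*\varphi_j,\varphi_j\ra
\]
satisfy $\Im p_j=1/c_j$ and $\sum_jc_j<\infty$. There exist $w_\pm\in H^s_+$ such that, for every $N\ge0$,
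\begin{equation}\label{main}
\limsup_{t\to\pm\infty}\Big\|u(t)-\sum_{j\le N}R_{p_j}(\cdot-c_jt)-2\Re\big(e^{iU_0}e^{itD^2}w_\pm\big)\Big\|_{H^s}\le C\Big(\sum_{j>N}c_j\Big)^{1/2},
\end{equation}
where $C$ depends only on $s$ and $\|u_0\|_{H^s}$.
\end{thm}

The proof uses the next theorem, which answers the spectral question in {\it(iii)}.

\begin{thm}\label{T2}
Under the same hypotheses, the limit
\[
Wg=\lim_{\tau\to+\infty}e^{i\tau L_{u_0}}\Pi\big(e^{iU_0}e^{-i\tau D}g\big)
\]
exists in $L^2$ for every $g\in L^2_+$. The operator $W$ is unitary from $L^2_+$ onto the orthogonal complement of the $\varphi_j$, and $L_{u_0}W=WD$. In particular, $L_{u_0}$ has no singular continuous spectrum.
\end{thm}

For the problem raised in \cite{MP} we obtain the full limit, in the optimal region and without any $L^1$ condition.

\begin{cor}\label{C}
Let $u_0\in H^s$ be real, $s>-1/2$, and let $1\le\ell(t)=o(|t|)$. Then
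\[
\lim_{|t|\to\infty}\big\|\la x/\ell(t)\ra^{-1}u(t)\big\|_{H^s}=0,\qquad \la x\ra=(1+x^2)^{1/2}.
\]
If $s\ge1/2$, the integral in \eqref{MP} tends to zero as $|t|\to\infty$ for every such $\ell$.
\end{cor}

\begin{rem}
Since solitons may be arbitrarily slow, Corollary \ref{C} fails for $\ell(t)=\eps|t|$, for every $\eps>0$.
\end{rem}

\begin{rem}\label{Rphase}
The radiation profile is explicit:
\begin{equation}\label{profile}
w_+=e^{i\theta(D)}g_0,\qquad g_0=W^*\Pi u_0,\qquad \theta(\xi)=-\frac1{2\pi}\int_\xi^\infty|\widehat g_0(\zeta)|^2\,\frac{d\zeta}\zeta .
\end{equation}
If $U_0$ has finite limits at $\pm\infty$, for instance if $u_0\in L^1$, then $e^{iU_0}$ can be absorbed into $w_\pm$ by \eqref{far} below, and the radiation is free. For $u_0=-\la x\ra^{-1}$ there are no solitons, and yet the solution is not asymptotic to any free wave (Section \ref{S5}).
\end{rem}

\begin{rem}\label{Rsum}
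If $\sum c_j^{1/2}<\infty$, and in particular if there are finitely many eigenvalues, one may sum over all $j$ in \eqref{main}, and the error tends to zero. In general the error tends to zero if $N=N(t)\to\infty$ slowly enough. A truncation of this kind appears in \cite{GG}. It cannot be avoided: for $u_0=\la x\ra^{-3/5}$ the complete series of solitons does not belong to $L^2$ at any time (Section \ref{S5}).
\end{rem}

Let us describe the method. The explicit formula conjugates translation in frequency, at time $t$, to a semigroup built from the data. We use this semigroup to carry a wave packet to infinite frequency, where the flow is given by a gauge transformation of the type introduced in \cite{Ta}. The error made along the way is quadratic in $u_0$, and therefore integrable without any decay. This determines the radiation up to a gauge depending on $u(t)$, which we identify through a global smoothing estimate.

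From \cite{GGM} we take the use of the unitary operator $\Omega_t$ below, and the passage from weak to strong limits by comparing norms. Our treatment of the solitons adapts arguments of \cite{GGM,GG,BKV2}. The proof of Theorem \ref{T2} uses Cook's method, Kato smoothness \cite{Ka}, and the limiting absorption scheme of Agmon and H\"ormander \cite{Ag,AH}.

Section \ref{S2} collects the preliminary estimates. Theorems \ref{T2} and \ref{T1} are proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} contains the proof of Corollary \ref{C} and the two examples.

\section{Preliminary estimates}\label{S2}

Throughout,
\[
\sigma=\min(s,-1/4),\qquad \nu=\sigma+1\in(1/2,1),\qquad \cD=\{g:\widehat g\in C_c^\infty(0,\infty)\}.
\]
We fix a real even $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. The conjugation $\mathcal Jf(x)=\overline{f(-x)}$ preserves $L^2_+$ and transforms $L_q$ into $L_{q(-\cdot)}$.

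For $k\in\Z$, let $[f]_{\alpha,k}$ be the norm of $f$ in $H^\alpha(k-1,k+1)$. We use the standard estimates
\[
\sum_k[f]_{\alpha,k}^2\approx\|f\|_{H^\alpha}^2,\qquad [fg]_{\alpha,k}\lesssim[f]_{\gamma,k}[g]_{\alpha,k}\quad(\gamma>1/2,\ |\alpha|\le\gamma).
\]
Let $q\in H^\sigma$ be real, with real primitive $U$, and put $b_k=[q]_{\sigma,k}$. Then $De^{iU}=qe^{iU}$. Since $0<\nu<1$ and $y\mapsto e^{iy}$ is Lipschitz,
\begin{equation}\label{gauge}
[e^{iU}-e^{iU(\tau)}]_{\nu,k}\lesssim[U-U(\tau)]_{\nu,k}\lesssim\sum_{|l-\tau|\le|k-\tau|+1}b_l .
\end{equation}
Thus $\sup_k[e^{iU}]_{\nu,k}<\infty$, and multiplication by $e^{iU}$ is bounded on $H^\alpha$ for $|\alpha|\le\nu$. By the same argument and the Leibniz rule, it is bounded for $|\alpha|\le s+1$ if $q\in H^s$. We also recall that, for $g\in L^2$ and $t\to+\infty$,
\begin{equation}\label{far}
e^{itD^2}g=\frac{e^{i\pi/4}}{\sqrt{4\pi t}}\,e^{-ix^2/4t}\,\widehat g\Big(-\frac x{2t}\Big)+o_{L^2}(1).
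\end{equation}

\begin{lem}\label{Lnorm}
Let $q\in H^r$ be real, $r\ge\sigma$, and let $K$ be large in terms of $\|q\|_{H^\sigma}$. Then $L_q+K\ge1$, and:

{\rm(a)} $L_q+K:H^\alpha_+\to H^{\alpha-1}_+$ is an isomorphism for $1/2\le\alpha\le r+1$, and $\|(L_q+K)^\alpha f\|_2\approx\|f\|_{H^\alpha}$ for $-1/2\le\alpha\le r+1$.

{\rm(b)} Suppose also that $q$ is bounded. For $\eta\ge0$, let $P_\eta=\one_{[-\eta,\infty)}(D)$ and let $L_{q,\eta}=P_\eta(D-q)$ act on $P_\eta L^2$. Then $\|(L_{q,\eta}^2+K^2)^{\sigma/2}f\|_2\approx\|f\|_{H^\sigma}$.

The constants depend only on the exponents, $K$ and $\|q\|_{H^r}$. They do not depend on $\eta$.
\end{lem}

\begin{proof}
(a) For small $\eps>0$, the Sobolev product theorem shows that $q$ maps $H^{\alpha-\eps}$ into $H^{\alpha-1}$ when $1/2\le\alpha\le r+1$. Hence the form of $L_q+K$ is comparable to $\|f\|^2_{H^{1/2}}$. This gives the case $\alpha=1/2$ and, by duality and interpolation, the equivalences for $|\alpha|\le1/2$. The isomorphisms follow by gaining $\eps$ derivatives at a time in $f=(D+K)^{-1}((L_q+K)f+\Pi(qf))$. The other equivalences follow by induction.

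(b) Let $\Lambda_k=(D^2+k^2)^{1/2}$ for $k\ge1$, and let $\delta=\sigma+1/2>0$. Rescaling the inequality $\|qf\|_{H^\sigma}\lesssim\|q\|_{H^\sigma}\|f\|_{H^\nu}$ gives
\[
\|\Lambda_k^\sigma(qf)\|_2\lesssim k^{-\delta}\|q\|_{H^\sigma}\|\Lambda_k^\nu f\|_2 .
\]
For $k\ge K$, the Neumann series therefore yields
\[
\|(L_{q,\eta}-ik)^{-1}f-(D-ik)^{-1}f\|_2\lesssim k^{-\nu-\delta}\|q\|_{H^\sigma}\|\Lambda_K^\sigma f\|_2 .
\]
In $L^2((K,\infty),k^{2\sigma+1}dk)$, the right side has norm $O(K^{-\delta}\|q\|_{H^\sigma}\|\Lambda^\sigma_Kf\|_2)$. On the other hand,
\[
\int_K^\infty\frac{k^{2\sigma+1}}{\lambda^2+k^2}\,dk\approx(\lambda^2+K^2)^\sigma\qquad(\lambda\in\R),
\]
with constants depending only on $\sigma$. The spectral theorem gives (b) for large $K$.
\end{proof}

We need the explicit formula only for smooth data, in the following operator form. It is established in \cite{Ge}; see also \cite[Section 4]{GGM}. In the notation of those papers, $\Omega_t=U(t)e^{itL_q^2}$.

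\begin{lem}[G\'erard]\label{LG}
Let $q\in C_c^\infty(\R)$ be real, and let $u\in C(\R;H^\infty)$ be the solution with data $q$. The equation
\begin{equation}\label{lin}
\partial_tw=iD^2w-2\Pi(u\,\partial_xw)-2\Pi(w\,\partial_x\Pi_-u)
\end{equation}
has a unitary propagator $\Omega_t:w(0)\mapsto w(t)$ on $L^2_+$, and
\begin{equation}\label{inter}
\Pi u(t)=\Omega_t\Pi q,\qquad L_{u(t)}\Omega_t=\Omega_tL_q,\qquad X^*\Omega_t=\Omega_t(X^*-2tL_q).
\end{equation}
Here $X^*-2tL_q$ denotes the maximal dissipative operator $e^{-itD^2}X^*e^{itD^2}+2t\Pi q\Pi$.
\end{lem}

It is known that $\sup_t\|u(t)\|_{H^\sigma}\le C(\|q\|_{H^\sigma})$; see \cite{Tb,KLV}. By \eqref{inter}, the quantities $\|(L_{u(t)}+K)^\alpha\Pi u(t)\|_2$ are conserved. Applying Lemma \ref{Lnorm}(a) inductively, we get
\begin{equation}\label{unif}
\sup_t\Big(\|u(t)\|_{H^s}+\|\Omega_t^{\pm1}\|_{H^\alpha_+\to H^\alpha_+}\Big)\le C(\|q\|_{H^s}),\qquad \sigma\le\alpha\le s+1 .
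\end{equation}

The next lemma is a smoothing estimate on arbitrarily long time intervals.

\begin{lem}\label{Lsm}
In the setting of Lemma \ref{LG}, for $T>0$ and $f\in L^2_+$,
\[
\int_0^T\!\!\int_\R\frac{|\Omega_tf(x)|^2}{\la x/T\ra^2}\,dx\,dt\le C(\|q\|_{H^\sigma})\,T\,\|f\|^2_{H^{-1/2}} .
\]
\end{lem}

\begin{proof}
For complex $t$ with $\Im t\ge0$, let $A(t)=X^*-2t(L_q+K)$. This is a bounded perturbation of $X^*-2tD$, whose semigroup is
\[
\widehat f(\xi)\mapsto e^{it(2\xi\eta+\eta^2)}\widehat f(\xi+\eta),\qquad\eta\ge0 .
\]
By the Dyson series, $e^{-i\eta A(t)}$ is holomorphic for $\Im t>0$ and strongly continuous up to the real axis. On the core $\{\widehat\psi\in C_c^\infty[0,\infty)\}$ we have $\Im\la X^*\psi,\psi\ra=-|\widehat\psi(0)|^2/4\pi$. Therefore
\[
-\Im\la A(t)\psi,\psi\ra\ge2\Im t\,\la(L_q+K)\psi,\psi\ra ,
\]
and for $\Im t>0$ this extends to the domain by closure. In particular, the semigroups are contractive.

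It follows that $G(t)=\la(A(t)-iT)^{-1}f,f\ra$ is holomorphic for $\Im t>0$ and continuous for $\Im t\ge0$. Put $M=\la(L_q+K)^{-1}f,f\ra$ and $\psi=(A(t)-iT)^{-1}f$. By the Cauchy--Schwarz inequality,
\[
\Im G(t)\ge2\Im t\,\la(L_q+K)\psi,\psi\ra\ge2\Im t\,|G(t)|^2/M .
\]
So $G$ is a Herglotz function with $|G(t)|\le M/(2\Im t)$. It is thus the Cauchy transform of a positive measure of mass at most $M/2$, and $\int_\R\Im G(t)\,dt\le\pi M/2$. For real $t$, \eqref{inter} gives
\[
\Im G(t)=\Im\la(X^*-2tK-iT)^{-1}\Omega_tf,\Omega_tf\ra=\int\frac{T\,|\Omega_tf(x)|^2}{(x-2tK)^2+T^2}\,dx .
\]
Restrict to $0\le t\le T$ and use $M\approx\|f\|^2_{H^{-1/2}}$.
\end{proof}

The last lemma contains the quadratic gain mentioned in the introduction. With $q,U,b_k$ as in \eqref{gauge}, define
\[
\omega(\tau)^2=\sum_k\frac{b_k^2}{\la k-\tau\ra^2}.
\]
Then $\omega(\tau)\to0$ as $|\tau|\to\infty$, and $\int\omega^2\,d\tau\approx\|q\|^2_{H^\sigma}$.

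\begin{lem}\label{Lerr}
Let $g\in\cD$, $\eta\ge0$, $\tau\in\R$, and $y=(1-P_\eta)\big(e^{iU}g(\cdot-\tau)\big)$. Then
\[
\|y\|_{H^\nu}\le C_g\,\omega(\tau),\qquad\|qy\|_{H^\sigma}\le C_g\,\omega(\tau)^2 .
\]
\end{lem}

\begin{proof}
Since $g$ has positive frequencies, $y=(1-P_\eta)h$ with $h=(e^{iU}-e^{iU(\tau)})g(\cdot-\tau)$. The right side of \eqref{gauge} is $O(\la k-\tau\ra^{3/2}\omega(\tau))$, and $g$ is a Schwartz function. Hence
\[
\|h\|_{H^\nu}+\|(x-\tau)h\|_{H^\nu}\lesssim\omega(\tau).
\]
This proves the first estimate. By Sobolev embedding in $\xi$, it also gives $\la\xi\ra^\nu|\widehat h(\xi)|\lesssim\omega(\tau)$. Now
\[
(x-\tau)y=(1-P_\eta)\big((x-\tau)h\big)-\frac i{2\pi}\widehat h(-\eta)e^{-i\eta x},
\]
and $[e^{-i\eta x}]_{\nu,k}\lesssim\la\eta\ra^\nu$. Consequently $[y]_{\nu,k}\lesssim\la k-\tau\ra^{-1}\omega(\tau)$. Multiply by $b_k$, square and sum.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S3}

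In this section $q=u_0$, $U=U_0$ and $L=L_q$. By Lemma \ref{Lnorm}(a), $e^{i\tau L}$ is uniformly bounded on $H^\sigma_+$ and on $H^\nu_+$.

\subsection*{Step 1: Existence of $W$}
For $g\in\cD$, the function $w_\tau=e^{iU}g(\cdot-\tau)$ solves $\partial_\tau w_\tau=-i(D-q)w_\tau$. Therefore
\[
\frac d{d\tau}\,e^{i\tau L}\Pi w_\tau=ie^{i\tau L}\Pi(q\,\Pi_-w_\tau).
\]
By Lemma \ref{Lerr} with $\eta=0$, the right side is integrable in $H^\sigma$. So $e^{i\tau L}\Pi w_\tau$ converges in $H^\sigma$ and, being bounded in $H^\nu$, also in $L^2$. Since $\Pi_-w_\tau\to0$, the limit has norm $\|g\|_2$. By density, $W$ exists on $L^2_+$ and is an isometry. The definition gives $e^{i\tau L}W=We^{i\tau D}$.

The spectrum of $L$ in $(-\infty,0]$ carries only the eigenfunctions $\varphi_j$. It thus remains to prove that
\begin{equation}\label{onto}
\rho(L)f\in\operatorname{Ran}W\qquad\text{for all }f\in\cD,\ \rho\in C_c^\infty(0,\infty).
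\end{equation}

\subsection*{Step 2: A resolvent bound}
Write $\|f\|_{\mathcal X}=\sup_k[f]_{\nu,k}$ and $\|f\|_{\mathcal Y}=\sum_k[f]_{\sigma,k}$. We claim that, for $f\in\cD$ and compact $I\subset(0,\infty)$,
\begin{equation}\label{LAP}
\sup\big\{\|(L-z)^{-1}f\|_{\mathcal X}:\ \Re z\in I,\ 0<|\Im z|\le1\big\}<\infty .
\end{equation}
Using $\mathcal J$, we may assume $\Im z>0$.

If \eqref{LAP} fails, there are $z_n\to\lambda\in I$, multiples $f_n\to0$ of $f$, and $m_n\in H^\nu_+$ such that $(L-z_n)m_n=f_n$ and $\|m_n\|_{\mathcal X}=1$. Set
\[
v_n=qm_n,\qquad h_n=(D-z_n)^{-1}\Pi_-v_n,\qquad F_n=m_n+h_n .
\]
Then $(D-q-z_n)F_n=f_n-qh_n$, and so
\begin{equation}\label{volt}
F_n(x)=i\int_{-\infty}^xe^{iz_n(x-y)+iU(x)-iU(y)}(f_n-qh_n)(y)\,dy .
\end{equation}
The integral is understood as the primitive of a distribution in $\mathcal Y$. By \eqref{gauge} and a partition of unity, this integral operator is bounded from $\mathcal Y$ to $\mathcal X$, uniformly for $\Re z_n\in I$ and $0\le\Im z_n\le1$.

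After passing to a subsequence, $m_n\to m$ in $H^\gamma_{\rm loc}$ for all $\gamma<\nu$. Here $m\in\mathcal X$ and $\operatorname{supp}\widehat m\subset[0,\infty)$. Since $(b_k)\in\ell^2$, it follows that $v_n\to v=qm$ in $H^\sigma$. Therefore
\[
h_n\to h=(D-\lambda)^{-1}\Pi_-v\quad\text{in }H^\nu,\qquad qh_n\to qh\quad\text{in }\mathcal Y .
\]
If $v=0$, then \eqref{volt} gives $\|m_n\|_{\mathcal X}\to0$, which is impossible. Thus $m\ne0$, $(D-\lambda)m=\Pi(qm)$, and $F=m+h$ satisfies
\begin{equation}\label{left}
F(x)=-i\int_{-\infty}^xe^{i\lambda(x-y)+iU(x)-iU(y)}(qh)(y)\,dy .
\end{equation}
In particular $(|F|^2)'=2\Im(qh\overline F)$, and
\[
\lim_{x\to+\infty}|F(x)|^2=2\Im\la h,v\ra+2\Im\int q|h|^2=0,
\]
because $(D-\lambda)^{-1}\Pi_-$ is symmetric. Hence also
\begin{equation}\label{right}
F(x)=i\int_x^\infty e^{i\lambda(x-y)+iU(x)-iU(y)}(qh)(y)\,dy .
\end{equation}

We now show that $m\in H^\nu$. For any $v'\in H^\sigma$, put $h'=(D-\lambda)^{-1}\Pi_-v'$. Define $F'$ from $h'$ by \eqref{left} for $x<0$ and by \eqref{right} for $x>0$. (Here primes are not derivatives.) Then
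\begin{equation}\label{tail}
[F']_{\nu,k}\lesssim\sum_{|l|\ge|k|-1}b_l[h']_{\nu,l},\qquad|k|\ge2 .
\end{equation}
For large $R$, let $\mathcal Kv'=(1-\chi(x/R))\,q\,(F'-h')$. Our $v$ satisfies
\[
v=\chi(x/R)v+\mathcal Kv .
\]
With $\eps_R^2=\sum_{|k|\ge R/2-1}b_k^2$, estimate \eqref{tail} gives $\|\mathcal K\|_{H^\sigma\to H^\sigma}\lesssim\eps_R$.

We claim the same bound for the stronger norm
\[
\|v'\|_B=\sum_{j\ge0}2^{j/2}\pi_j,\qquad \pi_j^2=\sum_{k\in A_j}[v']_{\sigma,k}^2,\qquad A_j=\{k:2^j\le1+|k|<2^{j+1}\}.
\]
Suppose $\|v'\|_B=1$, so that $\|v'\|_{\mathcal Y}\lesssim1$. The kernel of $(D-\lambda)^{-1}\Pi_-$ and each of its derivatives are $O(1/|x|)$ for $|x|\ge1$. To estimate $h'$ on $A_j$, split $v'$ by a partition of unity. Use the kernel bound for the part on $\bigcup_{i<j-2}A_i$, and boundedness from $H^\sigma$ to $H^\nu$ for the rest. With $\gamma_j=\sum_{i\ge j-2}\pi_i$, we obtain
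\[
\sup_{k\in A_j}[h']_{\nu,k}\lesssim2^{-j}+\gamma_j,\qquad
\Big(\sum_{k\in A_j}[h']_{\nu,k}^2\Big)^{1/2}\lesssim2^{-j/2}+\gamma_j\lesssim2^{-j/2},
\]
since $\sum_j2^{j/2}\gamma_j\lesssim1$. Let $\beta_j^2=\sum_{k\in A_j}b_k^2$. For $j\ge2$, \eqref{tail} then gives
\[
2^{j/2}\sup_{k\in A_j}[F']_{\nu,k}\lesssim\sum_{i\ge j-1}2^{(j-i)/2}\beta_i .
\]
By Young's inequality for sequences,
\begin{equation}\label{sq}
\sum_{j\ge2}2^j\sup_{k\in A_j}\big([F']_{\nu,k}+[h']_{\nu,k}\big)^2\lesssim1 .
\end{equation}
The Cauchy--Schwarz inequality in $j$ now yields $\|\mathcal K\|_{B\to B}\lesssim\eps_R$.

For large $R$, the series $v=\sum_{n\ge0}\mathcal K^n(\chi(x/R)v)$ therefore converges both in $H^\sigma$ and in $B$. So $v\in B$, and \eqref{sq} shows that $m=F-h\in H^\nu_+$. Then $\lambda>0$ is an eigenvalue of $L$, contrary to \cite{BKV1}. This proves \eqref{LAP}.

\subsection*{Step 3: Completeness}
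Let $\psi(\tau)=e^{-i\tau L}\rho(L)f$, with $f,\rho$ as in \eqref{onto}. By the spectral theorem, $\psi(\tau)$ is the limit in $H^\nu$, as $\eps\downarrow0$, of
\[
\frac1{2\pi i}\int e^{-i\tau\lambda}\rho(\lambda)\big[(L-\lambda-i\eps)^{-1}-(L-\lambda+i\eps)^{-1}\big]f\,d\lambda .
\]
Plancherel's theorem, \eqref{LAP} and Fatou's lemma give $\sup_k\int[\psi(\tau)]^2_{\nu,k}\,d\tau<\infty$. Hence $q\psi\in L^2(\R;H^\sigma)$. We may write $q\psi(\tau)=\int e^{-i\tau\lambda}v(\lambda)\,d\lambda$, with $v\in L^2(\R;H^\sigma)$ supported in $\operatorname{supp}\rho$. Define
\[
h(\tau)=\int e^{-i\tau\lambda}(D-\lambda)^{-1}\Pi_-v(\lambda)\,d\lambda .
\]
Then $h\in L^2(\R;H^\nu)$, and $h(\tau)\to0$ in $H^\nu$ by the Riemann--Lebesgue lemma. The function $F=\psi+h$ solves $i\partial_\tau F=(D-q)F+qh$, that is,
\[
\frac d{d\tau}\,e^{i\tau D}e^{-iU}F=-ie^{i\tau D}e^{-iU}qh .
\]
For $\phi\in H^{-\sigma}$ we have $\int[\phi(\cdot-\tau)]^2_{-\sigma,k}\,d\tau\lesssim\|\phi\|^2_{H^{-\sigma}}$. Thus
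\begin{align*}
\int_T^\infty|\la e^{-iU}qh,e^{-i\tau D}\phi\ra|\,d\tau
&\lesssim\int_T^\infty\sum_kb_k[h(\tau)]_{\nu,k}[\phi(\cdot-\tau)]_{-\sigma,k}\,d\tau\\
&\lesssim\|h\|_{L^2((T,\infty);H^\nu)}\|\phi\|_{H^{-\sigma}} .
\end{align*}
So $e^{i\tau D}e^{-iU}F$ converges in $H^\sigma$ as $\tau\to+\infty$. Being bounded in $H^\nu$, it converges in $L^2$, say to $g$. Therefore $\psi(\tau)-\Pi(e^{iU}e^{-i\tau D}g)\to0$ in $L^2$.

Lemma \ref{Lerr} for $-q$, complex conjugation and density show that $\Pi(e^{iU}e^{-i\tau D}\Pi_-g)\to0$. Hence $\rho(L)f=W\Pi g$, which is \eqref{onto}. \qed

\section{Proof of Theorem \ref{T1}}\label{S4}

Let $L=L_{u_0}$. By Theorem \ref{T2} and Lemma \ref{Lnorm}(a), $\|Wg\|_{H^\alpha}\approx\|g\|_{H^\alpha}$ for $\sigma\le\alpha\le s+1$. Moreover,
\begin{equation}\label{exp}
\Pi u_0=\sum_ja_j\varphi_j+Wg_0\quad\text{in }H^s_+,\qquad a_j=\la\Pi u_0,\varphi_j\ra,\qquad g_0=W^*\Pi u_0\in H^s_+ .
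\end{equation}
By \eqref{Wu}, $|a_j|^2=\pi c_j$. Since the $\lambda_j$ are bounded,
\begin{equation}\label{soltail}
\Big\|\sum_{j>N}a_j\varphi_j\Big\|_{H^s}^2\approx\sum_{j>N}c_j<\infty .
\end{equation}

In Steps 1--4, $t_n\to+\infty$ is an arbitrary sequence of times, and $q_n\in C_c^\infty$ is an arbitrary sequence of real functions converging to $u_0$ in $H^s$. Let $u_n$ and $\Omega_{n,t}$ be the objects of Lemma \ref{LG} for $q_n$. Write $L_n=L_{q_n}$, $\Omega_n=\Omega_{n,t_n}$ and $\kappa_n=1/(2t_n)$. By \eqref{inter},
\begin{equation}\label{Z}
Z_n(\tau):=e^{-i\tau(\kappa_nX^*-L_n)}=\Omega_n^*\,\Pi e^{-i\kappa_n\tau x}\,\Omega_n,\qquad\tau\ge0 .
\end{equation}

\subsection*{Step 1: Distribution of velocities}
We claim that
\begin{equation}\label{Zconv}
Z_n(T)\to e^{iTL}\quad\text{strongly on }L^2_+,\qquad T\ge0 .
\end{equation}
Let $f\in H^\nu_+$, $\psi(\tau)=e^{i(T-\tau)L}f$, and $S_\eps=\Pi\chi(\eps x)\chi(\eps D)$. As $\eps\to0$, $S_\eps\to1$ strongly on $H^\sigma_+$ and on $H^\nu_+$. Differentiating $Z_n(\tau)S_\eps\psi(\tau)$, we find
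\[
Z_n(T)S_\eps f-S_\eps e^{iTL}f=i\int_0^TZ_n(\tau)\big(L_nS_\eps-S_\eps L-\kappa_nX^*S_\eps\big)\psi(\tau)\,d\tau .
\]
By \eqref{Z} and \eqref{unif}, the operators $Z_n(\tau)$, $0\le\tau\le T$, are uniformly bounded on $H^\sigma_+$. Letting $n\to\infty$ and then $\eps\to0$ gives $Z_n(T)f\to e^{iTL}f$ in $H^\sigma$. The $Z_n(T)$ are contractions of $L^2_+$ and the limit is unitary, so \eqref{Zconv} follows.

For $f\in L^2_+$ and $\tau\ge0$ we deduce
\[
\int e^{-i\tau x/2t_n}|\Omega_nf|^2\,dx=\la Z_n(\tau)f,f\ra\to\la e^{i\tau L}f,f\ra .
\]
Let $\mu_f$ be the spectral measure of $f$ for $L$. By L\'evy's continuity theorem, for every closed set $E\subset\R$,
\begin{equation}\label{vel}
\limsup_{n\to\infty}\int_{\{-x/2t_n\in E\}}|\Omega_nf|^2\,dx\le\mu_f(E).
\end{equation}

\subsection*{Step 2: The solitons}
Fix an eigenpair $(\lambda,\varphi)=(\lambda_j,\varphi_j)$. Since $L_n\to L$ in norm from $H^\nu_+$ to $H^\sigma_+$, the resolvents converge in norm from $H^\sigma_+$ to $H^\nu_+$. For large $n$ there are thus normalized eigenpairs $(\lambda^n,\varphi^n)$ of $L_n$ with $\lambda^n\to\lambda$ and $\varphi^n\to\varphi$ in $H^\nu$. The reduced resolvents at these eigenvalues converge as well. By \eqref{Wu}, $\widehat{\varphi^n}(0)\to\widehat\varphi(0)$.

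For $\xi>0$ we have $(\xi-\lambda^n)\widehat{\varphi^n}=\widehat{q_n\varphi^n}$. Differentiating in $\xi$ shows that $X^*\varphi^n\in H^1_+$. Since $x\varphi^n=X^*\varphi^n+\frac i{2\pi}\widehat{\varphi^n}(0)$, it also gives
\[
(L_n-\lambda^n)X^*\varphi^n=-i\varphi^n+\frac i{2\pi}\widehat{\varphi^n}(0)\,\Pi q_n .
\]
Let $p^n=-\la X^*\varphi^n,\varphi^n\ra$ and $e^n=(X^*+p^n)\varphi^n$, so that $e^n\perp\varphi^n$. The last identity shows that $e^n$ converges in $L^2$ to some $e\perp\varphi$.

The sequence $p^n$ is bounded. Otherwise, along a subsequence, $\varphi^n/p^n\to0$ while $X^*(\varphi^n/p^n)\to-\varphi$, which is impossible because $X^*$ is closed. Closedness then shows that $\varphi$ is in the domain of $X^*$ and that $p^n\to p=-\la X^*\varphi,\varphi\ra$. By \eqref{Wu},
\[
\Im p=\frac{|\widehat\varphi(0)|^2}{4\pi}=\frac1{2|\lambda|}.
\]

Put $\psi_n=(\Omega_n\varphi^n)(\cdot-2\lambda^nt_n)$. From \eqref{inter},
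\[
(X^*+p^n)\psi_n=(\Omega_ne^n)(\cdot-2\lambda^nt_n).
\]
The right side tends weakly to zero, by \eqref{vel} and $\mu_e(\{\lambda\})=0$. Also, $\Omega_n\varphi^n$ is an eigenfunction of $L_{u_n(t_n)}$, so \eqref{Wu} and \eqref{inter} give $\widehat\psi_n(0)=\widehat{\varphi^n}(0)$.

Hence $\psi_n$ is bounded in the domain of $X^*$, and every weak limit $\psi$ satisfies $(X^*+p)\psi=0$ and $\widehat\psi(0)=\widehat\varphi(0)$. This means $\widehat\psi(\xi)=\widehat\varphi(0)e^{ip\xi}$. This function has $\|\psi\|_2=1=\|\psi_n\|_2$, so the convergence is strong. Using \eqref{Wu} once more, and writing $\lambda_j^n$ for $\lambda^n$, we conclude that
\begin{equation}\label{sol}
a_j(\Omega_n\varphi_j)(\cdot-2\lambda_j^nt_n)\to\frac i{x+p_j}=\Pi R_{p_j}\quad\text{in }L^2 .
\end{equation}

\subsection*{Step 3: The radiation up to a gauge}
Define
\begin{equation}\label{Un}
U_n(t,x)=\int_0^xq_n+\int_0^t\big(|D|u_n-u_n^2\big)(t',x)\,dt' ,
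\end{equation}
so that $\partial_xU_n=u_n$. We claim that, for every $g\in L^2_+$,
\begin{equation}\label{rad}
\Omega_nWg-e^{iU_n(t_n)}e^{it_nD^2}g\to0\quad\text{in }L^2 .
\end{equation}
It suffices to take $g\in\cD$. We first fix $n$. For $\tau\ge0$, let $\eta=\kappa_n\tau$ and
\[
v_\tau=e^{i\tau(\kappa_nx-D)}g=e^{-i\kappa_n\tau^2/2}e^{i\eta x}g(\cdot-\tau),\qquad w_\tau=e^{iU_n(0)}v_\tau .
\]
Then $\partial_\tau w_\tau=i(\kappa_nx-D+q_n)w_\tau$. Since $X^*\Pi w_\tau=\Pi(xw_\tau)$,
\begin{equation}\label{cook}
\frac d{d\tau}Z_n(\tau)\Pi w_\tau=iZ_n(\tau)\Pi(q_n\Pi_-w_\tau).
\end{equation}

To estimate the right side, note that
\[
Z_n(\tau)\Pi e^{i\eta x}=\Omega_n^*\,\Pi\,\big(e^{-i\eta x}\Omega_ne^{i\eta x}\big)P_\eta .
\]
The operator in parentheses is unitary on $P_\eta L^2$ and intertwines $L_{q_n,\eta}$ with $L_{u_n(t_n),\eta}$. By Lemma \ref{Lnorm}(b) and \eqref{unif}, $Z_n(\tau)\Pi e^{i\eta x}$ is therefore bounded on $H^\sigma$, uniformly in $n$ and $\tau$. Up to a constant phase,
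\[
\Pi_-w_\tau=e^{i\eta x}(1-P_\eta)\big(e^{iU_n(0)}g(\cdot-\tau)\big).
\]
Lemma \ref{Lerr} now gives
\begin{equation}\label{cook2}
\|Z_n(\tau)\Pi(q_n\Pi_-w_\tau)\|_{H^\sigma}\le C_g\,\omega_n(\tau)^2,
\end{equation}
where $\omega_n$ is the function $\omega$ associated with $q_n$.

Next we compute the limit of $Z_n(\tau)\Pi w_\tau$ as $\tau\to\infty$, still with $n$ fixed. Let $y_\tau(t)=e^{iU_n(t)}e^{itD^2}v_\tau$. Using $\partial_tU_n=|D|u_n-u_n^2$ and $\partial_xu_n-2\partial_x\Pi_-u_n=i|D|u_n$, one checks that
\[
\partial_ty_\tau=iD^2y_\tau-2u_n\partial_xy_\tau-2y_\tau\partial_x\Pi_-u_n,\qquad y_\tau(0)=w_\tau .
\]
Thus $\Pi y_\tau$ solves \eqref{lin} with the source term $-2\Pi(u_n\partial_x\Pi_-y_\tau)$. The functions $e^{-i\eta x}y_\tau(t)$ are bounded in $H^2$, uniformly for $\tau\ge0$ and $0\le t\le t_n$. Hence $\|\Pi_-y_\tau(t)\|_{H^1}=O(1/\eta)$, and Duhamel's formula gives
\[
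\Omega_n\Pi w_\tau-y_\tau(t_n)\to0\quad\text{in }L^2\text{ as }\tau\to\infty .
\]
Since $v_\tau=e^{i\eta(x-2t_nD)}g$ and $e^{it_nD^2}(x-2t_nD)=xe^{it_nD^2}$, we have
\[
y_\tau(t_n)=e^{i\eta x}Y_n,\qquad Y_n:=e^{iU_n(t_n)}e^{it_nD^2}g .
\]
By \eqref{Z}, it follows that $Z_n(\tau)\Pi w_\tau\to\Omega_n^*\Pi Y_n$.

Integrating \eqref{cook} and using \eqref{cook2}, we get for every $T>0$
\[
\|\Omega_n^*\Pi Y_n-Z_n(T)\Pi w_T\|_{H^\sigma}\le C_g\int_T^\infty\omega_n^2\,d\tau .
\]
Now let $n\to\infty$. The right side tends to $C_g\int_T^\infty\omega^2$, with $\omega$ associated with $u_0$. By \eqref{Zconv}, $Z_n(T)\Pi w_T$ tends to $e^{iTL}\Pi(e^{iU_0}e^{-iTD}g)$. Letting $T\to\infty$, we obtain $\Omega_n^*\Pi Y_n\to Wg$ in $H^\sigma$, hence weakly in $L^2$. Therefore $\la\Omega_nWg,Y_n\ra\to\|g\|_2^2$. Both vectors have norm $\|g\|_2$, and \eqref{rad} follows.

\subsection*{Step 4: The gauge}
Let $V_n=U_n(t_n)-U_n(0)$. With $\theta$ as in \eqref{profile}, we shall prove that
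\begin{equation}\label{phase}
V_n(-2t_n\xi)\to\theta(\xi)\quad\text{in }L^1_{\rm loc}(0,\infty).
\end{equation}
We need two facts. The first is
\begin{equation}\label{low}
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_t\|\one_{[-\delta,\delta]}(D)u_n(t)\|_2=0 .
\end{equation}
Indeed, $L$ is injective, so $LH^\nu_+$ is dense in $H^\sigma_+$. Choose $\psi\in H^\nu_+$ with $\Pi u_0-L\psi$ small in $H^\sigma$, and write
\[
\Pi u_n(t)=L_{u_n(t)}\Omega_{n,t}\psi+\Omega_{n,t}(\Pi q_n-L_n\psi).
\]
By \eqref{unif}, the last term is small in $H^\sigma$ for large $n$, uniformly in $t$. The Fourier transform of the first term on the right is bounded on $[0,1]$ by an $L^2$ function of size $O(\xi)$ plus a constant. More precisely, $|\widehat{u\phi}(\xi)|\lesssim\|u\|_{H^\sigma}\|\phi\|_{H^\nu}$ for $|\xi|\le1$, and so
\[
\|\one_{[0,\delta]}(D)L_{u_n(t)}\Omega_{n,t}\psi\|_2\lesssim\delta^{1/2}\|\psi\|_{H^\nu}.
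\]
This proves \eqref{low}.

The second fact concerns
\[
J_n[f](\xi)=\int_0^{t_n}|\Omega_{n,t}f(-2t_n\xi)|^2\,dt,\qquad J[g](\xi)=\frac1{4\pi}\int_\xi^\infty|\widehat g(\zeta)|^2\,\frac{d\zeta}\zeta .
\]
Lemma \ref{Lsm} gives
\begin{equation}\label{Jb}
\int_\R J_n[f](\xi)\,\la\xi\ra^{-2}\,d\xi\lesssim\|f\|^2_{H^\sigma}.
\end{equation}
Suppose that $f=f_0+Wg$, where $f_0$ is a finite combination of the $\varphi_j$ and $g\in\cD$. Statements \eqref{vel} and \eqref{rad} hold for every sequence of times tending to infinity. Together with \eqref{far}, they show that for each $\eps>0$
\[
\sup_{\eps t_n\le t\le t_n}\int_{-\infty}^0\Big||\Omega_{n,t}f(x)|^2-\frac1{4\pi t}\Big|\widehat g\Big(-\frac x{2t}\Big)\Big|^2\Big|\,dx\to0 .
\]
The times $t\le\eps t_n$ contribute $O(\eps)$ in $L^1(d\xi)$. Integrating in $t$ and substituting $\zeta=\xi t_n/t$, we find that $J_n[f]\to J[g]$ in $L^1(0,\infty)$.

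Such functions $f$ are dense in $H^\sigma_+$, and $J_n[\,\cdot\,](\xi)^{1/2}$ is a seminorm. Also, $J[g]\to J[g_0]$ locally uniformly on $(0,\infty)$ when $g\to g_0$ in $H^\sigma$. Hence \eqref{exp} and \eqref{Jb} imply
\begin{equation}\label{Jc}
J_n[\Pi q_n]\to J[g_0]=-\theta/2\quad\text{in }L^1_{\rm loc}(0,\infty).
\end{equation}

Now fix $\eps>0$, and let $\delta_n=\eps t_n^{-1/2}$ and $Q=\chi(D/\delta_n)$. By \eqref{Un},
\begin{align*}
V_n&=(1-Q)V_n+\int_0^{t_n}Q|D|u_n\,dt-2\Re\int_0^{t_n}Q\big((\Pi u_n)^2\big)\,dt-2Q\int_0^{t_n}|\Pi u_n|^2\,dt\\
&=:E_1+E_2+E_3+E_4 .
\end{align*}
Since $\partial_xV_n=u_n(t_n)-q_n$, we have for each fixed $\delta>0$
\[
\|E_1\|_2\lesssim\delta_n^{-1}\|\one_{[-\delta,\delta]}(D)(u_n(t_n)-q_n)\|_2+C_\delta .
\]
So $\|E_1\|_2=o(t_n^{1/2})$ by \eqref{low}. Next, \eqref{unif} gives $\|E_2\|_2\lesssim t_n\delta_n=\eps t_n^{1/2}$. Only the frequencies of $u_n$ in $[0,\delta_n]$ contribute to $E_3$, and $Q$ is uniformly bounded on $L^1$. Thus $\|E_3\|_1=o(t_n)$, again by \eqref{low}.

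Finally, $E_4(-2t_n\xi)$ is the convolution of $-2J_n[\Pi q_n]$ with a Schwartz approximate identity of width $(2t_n\delta_n)^{-1}\to0$. By \eqref{Jb} and \eqref{Jc}, it tends to $\theta$ in $L^1_{\rm loc}(0,\infty)$. After the change of variable $x=-2t_n\xi$, we conclude that
\[
\limsup_{n\to\infty}\|V_n(-2t_n\,\cdot)-\theta\|_{L^1(I)}\le C_I\,\eps
\]
for every compact $I\subset(0,\infty)$. This proves \eqref{phase}.

Combining \eqref{rad}, \eqref{phase} and \eqref{far}, we obtain
\begin{equation}\label{rad2}
\Omega_nWg-e^{iU_n(0)}e^{it_nD^2}e^{i\theta(D)}g\to0\quad\text{in }L^2,\qquad g\in L^2_+ .
\end{equation}

\subsection*{Step 5: Conclusion}
Fix $N$ and a sequence $t_n\to+\infty$. By continuity of the flow, of the primitive and of the eigenvalues, we can choose $q_n\to u_0$ so rapidly that
\[
\|u_n(t_n)-u(t_n)\|_{H^s}+\sup_{|x|\le t_n^2}|U_n(0,x)-U_0(x)|+t_n\sum_{j\le N}|\lambda_j^n-\lambda_j|\to0 .
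\]
For $M>0$, let $g=\one_{[0,M]}(D)g_0$ and $f=\sum_{j\le N}a_j\varphi_j+Wg$. Then $f\in H^{s+1}_+$. By \eqref{sol}, \eqref{rad2} and \eqref{far},
\[
\Omega_nf-\sum_{j\le N}\Pi R_{p_j}(\cdot-c_jt_n)-e^{iU_0}e^{it_nD^2}e^{i\theta(D)}g\to0\quad\text{in }L^2 .
\]
This sequence is bounded in $H^{s+1}$ by \eqref{unif}, so it also tends to zero in $H^s$.

Since $\Pi u_n(t_n)=\Omega_n\Pi q_n$, estimate \eqref{unif} gives, with $w_+=e^{i\theta(D)}g_0$,
\begin{multline*}
\limsup_{n\to\infty}\Big\|\Pi u(t_n)-\sum_{j\le N}\Pi R_{p_j}(\cdot-c_jt_n)-e^{iU_0}e^{it_nD^2}w_+\Big\|_{H^s}\\
\lesssim\|\Pi u_0-f\|_{H^s}+\|g_0-g\|_{H^s}.
\end{multline*}
Let $M\to\infty$, use \eqref{exp} and \eqref{soltail}, and take twice the real part. The sequence $t_n$ was arbitrary, so \eqref{main} holds as $t\to+\infty$.

For $t\to-\infty$, apply this result to the solution $u(-t,-x)$. Its data have primitive $-U_0(-x)$, eigenfunctions $\mathcal J\varphi_j$ and parameters $-\overline{p_j}$. If $w$ is its radiation profile, then \eqref{main} holds with $w_-=\mathcal Jw$, because $\mathcal Je^{itD^2}=e^{-itD^2}\mathcal J$. \qed

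\section{Proof of Corollary \ref{C} and two examples}\label{S5}

\begin{proof}[Proof of Corollary \ref{C}]
By symmetry we may let $t\to+\infty$. Multiplication by $\phi_t=\la x/\ell(t)\ra^{-1}$ is bounded on each $H^\alpha$, uniformly in $t$. In view of \eqref{main} and the density of $\cD$ in $H^s_+$, it suffices to consider
\[
v(t)=R_p(\cdot-ct),\quad c>0,\qquad\text{and}\qquad v(t)=e^{iU_0}e^{itD^2}g,\quad g\in\cD .
\]
In both cases $\phi_tv(t)$ is bounded in $H^{s+1}$. It tends to zero in $L^2$ by $\ell(t)=o(t)$, \eqref{far} and dominated convergence. Hence it tends to zero in $H^s$.

The integral in \eqref{MP} increases with $\ell$, so for the second assertion we may assume that $\ell(t)\to\infty$. Then
\[
\big\|\,[\,|D|^{1/2},\phi_t]\,\big\|_{L^2\to L^2}\lesssim\int|\xi|^{1/2}|\widehat\phi_t(\xi)|\,d\xi\lesssim\ell(t)^{-1/2}\to0,
\]
and the claim follows from the first assertion with $s=1/2$.
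\end{proof}

\subsection*{The example in Remark \ref{Rphase}}
If $u_0=-\la x\ra^{-1}$, then $L_{u_0}\ge0$. So there are no solitons, and $\|w_+\|_2=\|\Pi u_0\|_2\ne0$. For $\xi>0$ we have $U_0(-2t\xi)=\log(4t\xi)+o(1)$. By \eqref{main} and \eqref{far},
\[
e^{-itD^2}\Pi u(t)=e^{i\log t}\,(4D)^iw_++o_{L^2}(1),
\]
and this has no limit as $t\to+\infty$.

\subsection*{The example in Remark \ref{Rsum}}
Let $u_0=\la x\ra^{-3/5}$. Choose a Schwartz function $\phi$ whose integer translates are orthonormal and with $\operatorname{supp}\widehat\phi\subset[0,10]$. Let $N$ be large and $\ell\ge1$. Every $f$ in the span of $\phi(x/\ell-k)$, $1\le k\le N$, has at least half of its mass in $|x|\le2N\ell$. Hence
\[
\la L_{u_0}f,f\ra\le\big(10/\ell-c(N\ell)^{-3/5}\big)\|f\|_2^2 .
\]
Take $\ell=AN^{3/2}$ with $A$ large. The min-max principle gives $c_N\gtrsim N^{-3/2}$.

Since $u_0$ is even, $L_{u_0}$ commutes with $\mathcal J$. Each $\widehat\varphi_j$ may thus be taken real, and $p_j=i/c_j$. From $\la R_p,R_{p'}\ra=4\pi\Im(p+p')/|p-\overline{p'}|^2$ we obtain, for each fixed $t$,
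\[
\Big\|\sum_{j\le N}R_{p_j}(\cdot-c_jt)\Big\|_2^2\gtrsim_t\sum_{j,k\le N}\min(c_j,c_k)\ge N^2c_N\gtrsim N^{1/2}.
\]
All terms of the series are positive, so its sum does not belong to $L^2$.

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 151--218.

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. \textbf{30} (1976), 1--38.

\bibitem{BKV1} R. Badreddine, R. Killip and M. Vi\c san, \emph{Orbital stability of Benjamin--Ono multisolitons}, arXiv:2509.14153.

\bibitem{BKV2} R. Badreddine, R. Killip and M. Vi\c san, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{Be} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. \textbf{29} (1967), 559--592.

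\bibitem{FLMP} R. Freire, F. Linares, C. Mu\~noz and G. Ponce, \emph{On local energy decay for solutions of the Benjamin--Ono equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{41} (2024), 725--747.

\bibitem{GG} L. Gassot and P. G\'erard, \emph{Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution}, arXiv:2603.15419.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{Ge} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. \textbf{5} (2023), 593--603.

\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{Global well-posedness of the Benjamin--Ono equation in low-regularity spaces}, J. Amer. Math. Soc. \textbf{20} (2007), 753--798.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

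\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c san, \emph{Sharp well-posedness for the Benjamin--Ono equation}, Invent. Math. \textbf{236} (2024), 999--1054.

\bibitem{MP} C. Mu\~noz and G. Ponce, \emph{On the asymptotic behavior of solutions to the Benjamin--Ono equation}, Proc. Amer. Math. Soc. \textbf{147} (2019), 5303--5312.

\bibitem{On} H. Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan \textbf{39} (1975), 1082--1091.

\bibitem{PT1} H.-Y. Pan and S.-F. Tian, \emph{Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space}, arXiv:2605.25327.

\bibitem{PT2} H.-Y. Pan and S.-F. Tian, \emph{Soliton resolution conjecture and soliton gases for the Benjamin--Ono equation with infinite-order multisolitons in the sharp well-posedness space}, arXiv:2610.38198.

\bibitem{Tb} B. Talbut, \emph{Low regularity conservation laws for the Benjamin--Ono equation}, Math. Res. Lett. \textbf{28} (2021), 889--905.

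\bibitem{Ta} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{Wu} Y. Wu, \emph{Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator}, SIAM J. Math. Anal. \textbf{48} (2016), 1348--1367.

\end{thebibliography}

\end{document}
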